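\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\setlist[enumerate]{itemsep=-.3ex,label=(\roman*)}
\def\P{{\mathrm P}}
\def\E{{\mathrm E}}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cc}{\mathsf c}
\newcommand{\sk}{\mathsf s}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\tO}{\widetilde O}
\newcommand{\pto}{\stackrel{\sf p}{\longrightarrow}}
\newcommand{\dto}{\stackrel{\sf d}{\longrightarrow}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\allowdisplaybreaks

\begin{document}

\title{\LARGE On Rosenbaum's Optimal Matching Estimators}
\author{Claude}
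\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\citet{R89,R91} proposed forming matched samples by minimizing the total covariate distance, over pairings or over full matchings. Every match then depends on the whole sample, so the theory of nearest neighbor matching does not apply. We prove that optimal matching is nevertheless local: the probability that a unit's matches are affected by units more than $r$ typical spacings away is exponentially small in $r$. This yields a large sample theory for optimal full matching with Euclidean, Mahalanobis, or rank-based distances. For any covariate density, the estimator is consistent and is asymptotically normal around its conditional bias, with a variance strictly between the efficiency bound and that of single nearest neighbor matching. In smooth models with $d$ covariates the bias is $O(n^{-2/d})$. Unadjusted confidence intervals and randomization tests are therefore valid for $d=2,3$, and we show that they can fail for every $d\ge4$. For optimal pair matching with the ordinary Mahalanobis distance, we establish the validity up to dimension three conjectured by \citet{GR}.
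\end{abstract}

\section{Introduction}

Suppose that $n$ units are sampled from a population, and that for each one we record covariates $X\in\R^d$, a binary treatment $D$, and the outcome $Y=Y(D)$. The targets are the average treatment effect and its counterpart for the treated,
\[
\tau:=\E[Y(1)-Y(0)],\qquad \tau_{\rm t}:=\E[Y(1)-Y(0)\mid D=1].
\]
Matching estimates them by comparing units with similar covariates. In nearest neighbor (NN) matching each unit picks its own matches, with replacement. In {\it optimal matching} the units are placed in disjoint matched sets so as to minimize the total distance. The sets are either pairs \citep{R89} or, in a {\it full matching}, consist of one unit from one group and any number from the other \citep{R91}. Disjoint sets are the basis of the randomization tests and sensitivity analyses in \citet{R10}, and both designs are in routine use \citep{H04,HK}.

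NN matching is well understood. \citet{AI06,AI11} derived its bias and a central limit theorem, \citet{CH} found its limiting variance, and \citet{LDH} proved efficiency with a diverging number of matches. \citet{CHL} carried the last result over to distances between ranks, which \citet{R10} recommends. Their estimator uses Rosenbaum's distance, but it still matches with replacement.

Much less is known about the designs for which that distance was intended. For pair matching, \citet{AI12} and \citet{AS} give limit theorems when the matching discrepancies are negligible, and \citet{Sav} shows inconsistency when controls are locally scarce. \citet{GR} prove that the paired randomization test is valid for $d=1$ and conjecture that this extends to $d\le3$. \citet{Jin} recently proved such an extension for the {\it squared} distance, using its quadratic structure, and left the conjecture for the ordinary distance open. For optimal full matching under random sampling, we know of no result giving the limiting variance or the exact order of the bias.

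The obstacle is that one unit can displace a second, which displaces a third, and so on across the sample. \citet{Sav} remarks that such cascades may well be rare. We prove that their range has an exponential tail (Theorem \ref{thm:local}). From this we obtain the consistency, limit law, and bias of optimal full matching (Theorem \ref{thm:main}). We also find that it has a strictly smaller limiting variance than single NN matching, as the simulations of \citet{SHS} suggest. Theorems \ref{thm:pair} and \ref{thm:rand} treat pair matching and randomization tests, and settle the conjecture of \citet{GR} under smoothness conditions of the kind used by \citet{Jin}. All of these results allow rank-based distances.

Theorem \ref{thm:local} is a stabilization result in the sense of \citet{PY}. The closest earlier results concern maximum weight matchings with independent edge weights, on locally tree-like graphs \citep{GNS,LS} and on lattices \citep{KR}. Our proof uses the extreme dual solution of \citet{SS}. The shortest-path structure of such a dual solution was exploited by \citet{Mor} for the random assignment problem, and the device of probing that problem with an extra vertex appears in \citet{Was}. We combine these ideas with a local modification argument of a type familiar in percolation \citep{AG}.

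\medskip\noindent{\bf Paper organization.} Section \ref{sec:setup} defines the designs and estimators, and Section \ref{sec:main} states the main results. Section \ref{sec:balance} studies covariate balance. Section \ref{sec:local} gives the locality theorem behind them. The appendix contains the proofs.

\section{Setup}\label{sec:setup}

Let $(X_i,D_i,Y_i(0),Y_i(1))$, $i\le n$, be independent copies of $(X,D,Y(0),Y(1))$, of which we observe $(X_i,D_i,Y_i)$. Throughout, $d\ge2$ and $p\in[1,2]$ are fixed, $|\cdot|$ is the Euclidean norm, and $B(x,r)$ is a closed ball. The procedure has three steps.

\step{Step 1.} Choose a distance. To use the raw covariates, put $\hat U_i=U_i=X_i$. To use ranks, put $\hat U_i=\hat{\mathbf F}_n(X_i)$ and $U_i=\mathbf F(X_i)$, where $\hat{\mathbf F}_n$ and $\mathbf F$ apply the empirical and population marginal distribution functions to each coordinate. The cost of matching $i$ with $j$ is
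\[
|\hat A(\hat U_i-\hat U_j)|^p,
\]
where the matrix $\hat A$ is computed from $\mathcal G:=\{(X_i,D_i)\}_{i\le n}$. The choice $\hat A=\hat\Sigma^{-1/2}$, with $\hat\Sigma$ the sample covariance matrix of the $\hat U_i$'s, gives the Mahalanobis distance for $p=1$ and its square for $p=2$.

\step{Step 2.} Match. A {\it full matching} partitions all units into sets, each with one unit of one group and at least one of the other. A {\it pair matching} gives each treated unit its own control. The cost of a matching is the sum of the costs of all treated--control pairs that share a set. Take a matching of least cost, breaking ties by any rule based on $\mathcal G$. The {\it partners} $\cJ(i)$ of unit $i$ are the members of its set that belong to the other group. Under our assumptions a matching exists with probability tending to one; otherwise no unit has partners.

\step{Step 3.} Estimate. Given functions $\hat\mu_0,\hat\mu_1$, set $\hat Y_i(D_i):=Y_i$ and, for $\omega=1-D_i$,
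\[
\hat Y_i(\omega):=\frac1{\#\cJ(i)}\sum_{j\in\cJ(i)}\big[Y_j+\hat\mu_\omega(\hat U_i)-\hat\mu_\omega(\hat U_j)\big].
\]
After full matching, $\hat\tau^{\rm bc}$ is the average of $\hat Y_i(1)-\hat Y_i(0)$ over all units. After pair matching, $\hat\tau_{\rm t}^{\rm bc}$ is its average over the treated. The unadjusted estimators $\hat\tau$ and $\hat\tau_{\rm t}$ take $\hat\mu_0=\hat\mu_1=0$. Thus $\hat\tau$ is the usual average of within-set differences in means, weighted by set size.

\section{Main Results}\label{sec:main}

Let $e(u):=\P(D=1\mid U=u)$, let $\mu_\omega(u)$ and $\sigma^2_\omega(u)$ be the mean and variance of $Y(\omega)$ given $U=u$, and put $\varepsilon_i:=Y_i-\mu_{D_i}(U_i)$. The {\it weight} $W_i$ of a unit in a full matching is the size of its set divided by the number of members from its own group. The {\it imbalance} in a function $g$ is
\[
\Delta_\omega(g):=\frac1n\sum_{i:D_i=1-\omega}\frac1{\#\cJ(i)}\sum_{j\in\cJ(i)}[g(U_j)-g(U_i)].
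\]
With the conditional bias $B_n:=\Delta_1(\mu_1)-\Delta_0(\mu_0)$, we have
\begin{equation}\label{eq:dec}
\hat\tau=\frac1n\sum_{i=1}^n(2D_i-1)W_iY_i=\frac1n\sum_{i=1}^n(\mu_1-\mu_0)(U_i)+\frac1n\sum_{i=1}^n(2D_i-1)W_i\varepsilon_i+B_n .
\end{equation}

The first assumption involves no smoothness and no restriction on the support.

\begin{assumption}\label{asp:basic}\leavevmode
\begin{enumerate}
\item $D$ is independent of $(Y(0),Y(1))$ given $U$, and $\eta\le e(U)\le1-\eta$ for some $\eta>0$.
\item $U$ has a Lebesgue density $f$, and $\E[Y(0)^2+Y(1)^2]<\infty$.
\item $\hat A=A+O_\P(n^{-1/2})$ for a fixed nonsingular matrix $A$.
\end{enumerate}
\end{assumption}

The second is used for the bias, and the third for its correction by regression.

\begin{assumption}\label{asp:smooth}\leavevmode
\begin{enumerate}
\item The support $\mathcal U$ of $U$ is compact and convex, and equals $[0,1]^d$ if ranks are used. On $\mathcal U$, $f$ is positive and $f,e$ are Lipschitz.
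\item For $\omega=0,1$, $\nabla\mu_\omega$ and $\sigma_\omega^2$ are Lipschitz on $\mathcal U$, and $\E[Y(\omega)^4\mid U]$ is bounded.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{asp:reg}
For $\omega=0,1$, the Lipschitz constant of $\hat\mu_\omega-\mu_\omega$ on $\mathcal U$ is $O_\P(n^{-\gamma})$ for some $\gamma>1/2-1/d$.
\end{assumption}

With ranks, $U$ and $X$ generate the same $\sigma$-field up to null sets, and the Mahalanobis matrix satisfies Assumption \ref{asp:basic}(iii) without any moment condition on $X$. Assumption \ref{asp:reg} is the first-derivative condition of \citet{CHL}, who discuss its verification for series estimators.

The limiting variance involves one distribution-free function. Put a treated point at the origin, and add independent Poisson processes of treated points and controls on $\R^d$, with intensities $q$ and $1-q$. Form the optimal full matching of the points in $B(0,r)$ for the cost $|u-v|^p$. By Theorem \ref{thm:local}, the weight of the origin is almost surely constant for large $r$. Call this value $W(q)$ and define
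\[
\nu(q):=\Var W(q),
\]
which depends only on $q$, $d$, and $p$. The efficiency bound of \citet{Hahn} is
\[
\sigma^2_{\rm eff}:=\Var\big[(\mu_1-\mu_0)(U)\big]+\E\Big[\frac{\sigma_1^2(U)}{e(U)}+\frac{\sigma_0^2(U)}{1-e(U)}\Big].
\]

\begin{theorem}[Main Theorem]\label{thm:main}
Let Assumption \ref{asp:basic} hold and use optimal full matching.
\begin{enumerate}
\item (Consistency and normality) $\hat\tau\pto\tau$ and $\sqrt n(\hat\tau-B_n-\tau)\dto N(0,\sigma^2)$, where, with $e=e(U)$,
\begin{equation}\label{eq:var}
\sigma^2:=\sigma^2_{\rm eff}+\E\big[e\,\nu(e)\,\sigma_1^2(U)+(1-e)\,\nu(1-e)\,\sigma_0^2(U)\big].
\end{equation}
\item (Efficiency) Let $\alpha_d$ be the second moment of the volume of the typical Voronoi cell of a unit-intensity Poisson process. For every $q\in(0,1)$,
\[
0<\nu(q)<\nu_{\rm NN}(q):=\frac{1-q}q+(\alpha_d-1)\Big(\frac{1-q}q\Big)^2 .
\]
\item (Bias) Under Assumption \ref{asp:smooth}, $B_n=b_n+o_\P(n^{-1/2})$ for a deterministic $b_n=O(n^{-2/d})$. In particular,
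\[
\sqrt n(\hat\tau-\tau)\dto N(0,\sigma^2)\qquad\text{if }d\le3 .
\]
If Assumption \ref{asp:reg} also holds, then $\sqrt n(\hat\tau^{\rm bc}-\tau)\dto N(0,\sigma^2)$ for every $d$.
\item (Variance estimation) If $\max_{i,\omega}|\hat\mu_\omega(\hat U_i)-\mu_\omega(U_i)|\pto0$, then
\[
\frac1n\sum_{i=1}^n\Big[(\hat\mu_1-\hat\mu_0)(\hat U_i)+(2D_i-1)W_i\big(Y_i-\hat\mu_{D_i}(\hat U_i)\big)-\hat\tau\Big]^2\pto\sigma^2 .
\]
\end{enumerate}
\end{theorem}

Replacing $\nu$ by $\nu_{\rm NN}$ in \eqref{eq:var} gives the limiting variance of single NN matching found by \citet{CH}. So, unless the outcomes are noiseless, full matching is strictly more precise than single NN matching, for every dimension and every propensity score. It never attains the efficiency bound. The variance is the same for raw covariates and for ranks, and it does not depend on $A$.

Pair matching needs a local surplus of controls, as the example of \citet{Sav} shows.

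\begin{theorem}[Pair matching]\label{thm:pair}
Let Assumptions \ref{asp:basic} and \ref{asp:smooth} hold with $\sup e<1/2$, and use optimal pair matching. If $d\le3$, then $\sqrt n(\hat\tau_{\rm t}-\tau_{\rm t})\dto N(0,\sigma_{\rm t}^2)$, where
\[
\sigma_{\rm t}^2:=\frac{\Var[(\mu_1-\mu_0)(U)\mid D=1]+\E[\sigma_0^2(U)+\sigma_1^2(U)\mid D=1]}{\P(D=1)} .
\]
Under Assumption \ref{asp:reg}, the same limit holds for $\hat\tau_{\rm t}^{\rm bc}$ for every $d$.
\end{theorem}

The level-$\alpha$ {\it randomization test} permutes the treatment labels uniformly and independently within the matched sets. It rejects when $|\hat\tau|$, or $|\hat\tau_{\rm t}|$ for pairs, exceeds the $1-\alpha$ quantile of its permutation distribution. The test is not exact, because the matches are inexact and the sets depend on the labels.

\begin{theorem}[Randomization inference]\label{thm:rand}
Let Assumptions \ref{asp:basic} and \ref{asp:smooth} hold, with $Y(0)=Y(1)$, $\E\sigma_0^2(U)>0$, and $d\le3$. After optimal full matching, the rejection probability tends to $\alpha$. The same holds after optimal pair matching if $\sup e<1/2$.
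\end{theorem}

For pairs on raw covariates, the unadjusted results with $p=2$ are due to \citet{Jin}. The case $p=1$ is the one conjectured by \citet{GR}.

\section{Covariate Balance}\label{sec:balance}

Partners are typically about $n^{-1/d}$ apart. Bounding the imbalance term by term therefore cannot give $o_\P(n^{-1/2})$, even for $d=2$. The next theorem shows that the first-order terms cancel. It also shows that estimating the distance changes few matches. The {\it oracle matching} is the optimal one for the costs $|A(U_i-U_j)|^p$, and $\tO$ hides powers of $\log n$.

\begin{theorem}[Balance]\label{thm:bal}
Let Assumptions \ref{asp:basic} and \ref{asp:smooth}(i) hold. Use either full matching, or pair matching with $\sup e<1/2$ and $\omega=0$.
\begin{enumerate}
\item If $\nabla g$ is Lipschitz on $\mathcal U$, then $\Delta_\omega(g)=b_{\omega,n}(g)+o_\P(n^{-1/2})$ for a deterministic $b_{\omega,n}(g)=O(n^{-2/d})$.
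\item The fraction of units whose partners differ from their oracle partners is $\tO_\P(n^{-(d-1)/(2d)})$ if $d\ge3$, and $\tO_\P(n^{-1/8})$ if $d=2$.
\item $n^{-1}\sum_i\sum_{j\in\cJ(i)}|U_i-U_j|=\tO_\P(n^{-1/d})$.
\end{enumerate}
\end{theorem}

For full matching, neither the order $n^{-2/d}$ nor the restriction $d\le3$ can be improved.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $d\ge4$, and use optimal full matching with the Euclidean or Mahalanobis distance, on raw covariates or on ranks. There is a model with $Y(0)=Y(1)$ that satisfies Assumptions \ref{asp:basic} and \ref{asp:smooth} and has $\liminf n^{2/d}b_n>0$. In this model the rejection probability of the randomization test has lower limit above $\alpha$ if $d=4$, and tends to one if $d\ge5$.
\end{theorem}

\section{Locality of Optimal Matching}\label{sec:local}

We now rescale so that neighboring units are a distance of order one apart, and use the cost $\cc(u,v):=|u-v|^p$.

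\begin{assumption}\label{asp:poi}
For some $a\in(0,1)$, the compact convex set $Q\subset\R^d$ contains a ball of radius $a\diam Q$. The configuration $\xi$ consists of independent Poisson processes of treated points and controls on $Q$, with measurable intensities $\lambda_1,\lambda_0$ taking values in $[a,1/a]$. For pair matching, $\lambda_0\ge(1+a)\lambda_1$.
\end{assumption}

Write $\xi^x$ for $\xi$ with a point added at $x\in Q$. This point may belong to either group for full matching, and is treated for pair matching.

\begin{theorem}[Exponential locality]\label{thm:local}
Under Assumption \ref{asp:poi} there are $C,c>0$, depending only on $(a,d,p)$, such that for all $x\in Q$ and $r>0$ each of the following has probability at least $1-Ce^{-cr}$.
\begin{enumerate}
\item For either design, the partners of $x$ in the optimal matching of $\xi^x\cap B(x,t)$ are the same for all $t\ge r$.
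\item For full matching with $B(x,r)\subset Q$, there is a $\delta>0$, determined by $\xi\cap B(x,r)$, with the following property. Move each point of $\xi\cap B(x,r)$ by at most $\delta$, and replace the rest of $\xi$ by any finite configuration in $\R^d\setminus B(x,r/2)$. In every optimal matching of every configuration so obtained, the matched set of $x$ consists of the same units.
\end{enumerate}
\end{theorem}

The idea is as follows. A change at one point propagates along a single path, called a chain, whose edges satisfy the dual constraints with equality. Suppose that a chain passes through a typical region. We clear that region and insert at most three points, at which the chain ends. The dual variables along the earlier part of the chain are kept exactly, so duality certifies that this part is unchanged. Exact preservation is a constraint of codimension one. It costs only a constant factor in probability, because the original continuation of the chain obeyed the same constraint. Ending in a region is thus at least a fixed fraction as likely as passing through it, and this forces exponential decay.

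\section{Conclusion}

Optimal pair and full matchings are local, although they are defined by a global optimization. This makes their large sample analysis possible, with or without ranks. Several questions remain. We have no closed form for $\nu$. The bias results require a density bounded away from zero, which excludes nontrivial Gaussian copulas. Matching on an estimated propensity score is not covered, since its estimation error is much larger than the spacing between units.

\appendix

\section{Proofs of Main Results}

\subsection{Preliminaries}

Constants $C,c>0$ may change from line to line. We use the Mecke formula \citep[Chapter 4]{LP}: for a Poisson process $\xi$ with intensity measure $\lambda$, and $H\ge0$,
\[
\E\sum_{w_1,\dots,w_k\in\xi\text{ distinct}}H(w_1,\dots,w_k,\xi\setminus\{w_1,\dots,w_k\})=\int\E H(w_1,\dots,w_k,\xi)\,{\rm d}\lambda^k .
\]

\step{Duality.} In a finite configuration, $u$ denotes a treated point, $v$ a control, and $w$ either. A set $\cM$ of treated--control edges is {\it admissible} if every treated point has degree at least one, and every control has degree at least one (full) or at most one (pair). For full matching we also allow a set $S$ of {\it exempt} controls, whose degrees are unconstrained; by default $S=\emptyset$. A configuration is {\it solvable} if it contains both groups (full), or more controls than treated points (pair).

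A cheapest admissible set has no removable edge, so its components are stars (full) or single edges (pair). The cheapest admissible sets are thus the optimal matchings, and their components are the matched sets. An isolated control is called {\it free}, and counts as a matched set.

A vector $y$ is {\it feasible} if $y_u\ge0$, if $y_v\ge0$ (full) or $y_v\le0$ (pair), and if every slack $\sk(u,v):=\cc(u,v)-y_u-y_v$ is nonnegative. An edge with zero slack is {\it tight}. For admissible $\cM$ and feasible $y$,
\begin{equation}\label{eq:gap}
\sum_{uv\in\cM}\cc(u,v)-\sum_{w\notin S}y_w=\sum_{uv\in\cM}\sk(u,v)+\sum_wy_w\big(\deg_{\cM}w-\ind\{w\notin S\}\big).
\end{equation}
Every term on the right is nonnegative. By linear programming duality and total unimodularity, they all vanish if and only if $\cM$ is optimal and $y$ is optimal, in the sense of maximizing $\sum_{w\notin S}y_w$. In particular, {\it deleting whole matched sets preserves the optimality of both $\cM$ and $y$}.

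A configuration is {\it generic} if its edge costs are linearly independent over $\mathbb Q$. The optimal matching is then unique. A nontrivial rational combination of costs is real-analytic on the connected set of configurations of distinct points. It is not identically zero, as its mixed derivatives in $(u,v)$ show. Hence configurations with a density are almost surely generic. By translation invariance one point may be held fixed. Statements with a second fixed point are meant for almost every position of that point.

In a solvable configuration the optimal vectors $y$ form a compact set. By \eqref{eq:gap}, this set is closed under taking the maximum on treated points and the minimum on controls. So one optimal vector $y^*$ is smallest at every control, and it vanishes on $S$.

Given an optimal $y$, a control $v$ is a {\it sink} in the following cases. For pair matching, $v$ is free. For full matching, either $y_v=0$ or $v$ has a partner of degree at least two. At a sink, $y_v=y_v^*$. A {\it path} is a sequence $v_0,u_0,v_1,u_1,\dots$ of distinct points in which each $\{v_j,u_j\}$ is a two-point matched set. For optimal $y$,
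\begin{equation}\label{eq:path}
y_{v_0}-y_{v_m}=\sum_{j<m}\big[\cc(u_j,v_j)-\cc(u_j,v_{j+1})\big]+\sum_{j<m}\sk(u_j,v_{j+1}).
\end{equation}
A tight path therefore maximizes the first sum among paths with the same ends. In a generic configuration it is determined by its ends, whichever optimal $y$ is used. A {\it cluster} is a component of the graph of $y^*$-tight edges.

\begin{lemma}\label{lem:str}
Consider a generic solvable configuration.
\begin{enumerate}
\item From each control $v_0$ there is exactly one $y^*$-tight path to a sink, called its {\rm chain}. All chains in a cluster end in the same matched set.
\item If $y$ is optimal and a $y$-tight path ends at a sink of $y$, then the path is a chain and $y=y^*$ along it.
\item For full matching, exempting $v_0$ does not increase $y^*$ at any control, and leaves it unchanged outside the cluster of $v_0$.
\item For pair matching, delete $v_0$, or add a treated point $w$ in generic position such that $v_0$ minimizes $\cc(w,v)-y^*_v$. Only treated points on the chain of $v_0$ change partners.
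\end{enumerate}
\end{lemma}

For optimal $y$, define the {\it radius} $\rho_w:=(y_w)_+^{1/p}$. A tight edge $uv$ has length at most $\rho_u+\rho_v$. In a solvable configuration, call a location $x$ {\it $\ell$-covered} if $B(x,\ell)$ contains points of both groups (full) or a free control (pair). In an unsolvable one, no location is covered. Feasibility gives $\rho_w\le|w-x|+\ell$ for every $\ell$-covered $x$. Suppose that the configuration lies in a convex set $Q\ni z$ and that all of $Q\cap B(z,5L)$ is $\ell$-covered, where $L>2\ell$. Then
\begin{equation}\label{eq:rad}
\rho_w\le\ell+(|w-z|-5L)_+\quad\text{for all }w.
\end{equation}
Under \eqref{eq:rad}, {\it a tight edge that meets $B(z,4L)$ has length at most $2\ell$}. Indeed, if $x'\in B(z,4L)$ lies on the edge $uv$, then $\min(|u-x'|,L)+\min(|v-x'|,L)\le2\ell$.

\begin{lemma}\label{lem:cov}
Under Assumption \ref{asp:poi}, add at most two points to $\xi$. There are a constant $M$ and events $\mathcal B(x,R)$, determined by the Poisson points in $B(x,MR)$, with $\P(\mathcal B(x,R))\le Ce^{-cR^d}$ and the following property. If $x\in Q$ is not $\ell$-covered, where $1\le\ell\le\diam Q$, then $\mathcal B(x,2^j\ell)$ occurs for some integer $j\ge0$. For full matching one can take $M=1$ and $j=0$.
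\end{lemma}

The next lemma is the central estimate.

\begin{lemma}\label{lem:chain}
Under Assumption \ref{asp:poi}, add to $\xi$ a control $v_0$ and at most one other point $x$. For every $r>0$,
\[
\P\big(\text{the chain of $v_0$ leaves }B(v_0,r)\big)\le Ce^{-cr}.
\]
For full matching this holds conditionally on the points outside $B(v_0,r)$, any of which may be deleted or, if controls, exempted. For full matching it also holds when $\lambda_0$ is any sufficiently large constant $\Lambda$, with $C,c$ independent of $\Lambda$.
\end{lemma}

Finally, put $h_n:=n^{-1/d}$, $Z_i:=AU_i/h_n$, $\hat Z_i:=\hat A\hat U_i/h_n$, and $\delta_n:=n^{-(d-1)/(2d)}\log n$. Apply Bernstein's inequality in each coordinate, conditionally on $(U_i,U_j)$, and take a union bound. With probability tending to one, for all $i,j$,
\begin{equation}\label{eq:osc}
|(\hat U_i-\hat U_j)-(U_i-U_j)|\le C\sqrt{|U_i-U_j|\log n/n}+C\log n/n .
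\end{equation}
Together with Assumption \ref{asp:basic}(iii), this gives, with probability tending to one,
\begin{equation}\label{eq:pert}
|(\hat Z_i-\hat Z_j)-(Z_i-Z_j)|\le\delta_n(1+|Z_i-Z_j|)\quad\text{for all }i,j.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

\step{Step 1: tails of the weights.} Let $K(i)$ count the units of the other group for which $i$ is a nearest member of group $D_i$. If $i$ has at least two partners, then all are counted in $K(i)$, since otherwise one edge could be rerouted at a lower cost. Hence $W_i\le2+K(i)$.

We use the cone argument of \citet{Stone}. After changing $\hat A$ on an event of vanishing probability, we may assume $\|\hat AA^{-1}-I\|\le1/100$. Cover $\R^d$ by finitely many cones with apex $A\hat U_i$ and angular diameter $20^\circ$. In each cone, order the other points $A\hat U_j$ by distance from the apex. If $k$ precedes $j$, the cosine rule gives $|\hat Z_k-\hat Z_j|<|\hat Z_i-\hat Z_j|$. So the units counted in $K(i)$ come before the first member of group $D_i$ in their cone. The labels are independent given the covariates, and therefore
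\begin{equation}\label{eq:tail}
\P(W_i>t\mid X_1,\dots,X_n,D_i,Y_i)\le Ce^{-ct}.
\end{equation}

\step{Step 2: a law of large numbers.} Let $q_i:=D_ie(U_i)+(1-D_i)(1-e(U_i))$ and $m_k(q):=\E W(q)^k$. We claim that, for integrable $H_i=H(U_i,D_i,Y_i)$ and $k=1,2$,
\begin{equation}\label{eq:lln}
\frac1n\sum_iW_i^kH_i\pto\E[m_k(q_1)H_1].
\end{equation}
Condition on the data of two units $i\ne j$. Almost surely $U_i$ and $U_j$ are distinct Lebesgue points of $ef$ and $(1-e)f$ at which $f>0$. Fix $r$. The other points in $B(Z_i,r)$ and $B(Z_j,r)$, recentered, converge jointly in total variation to two independent homogeneous Poisson configurations. By \eqref{eq:pert} and Theorem \ref{thm:local}(ii), $W_i$ and $W_j$ equal the weights computed from these two balls, except with a probability that vanishes as $n\to\infty$ and then $r\to\infty$.

Optimal full matching is invariant under dilation and under exchange of the groups. So the limiting weights are conditionally independent copies of $W(q_i)$ and $W(q_j)$. For bounded $\varphi$ and $H$, put $\bar\varphi(q):=\E\varphi(W(q))$. Dominated convergence gives
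\[
\E\big[(\varphi(W_i)-\bar\varphi(q_i))H_i\,(\varphi(W_j)-\bar\varphi(q_j))H_j\big]\to0
\]
uniformly in $i\neq j$. This proves \eqref{eq:lln} with $W^k$ and $H$ truncated, and \eqref{eq:tail} removes the truncation.

Apply \eqref{eq:lln} with a constant propensity score $q$ and $H=D$. Since $\sum_iD_iW_i=n$, we get $m_1(q)=1/q$.

\step{Step 3: parts (i) and (iv).} Taking $k=1$ and $H=(2D-1)Y$ gives consistency. Given $\mathcal G$, the terms of $n^{-1/2}\sum_i(2D_i-1)W_i\varepsilon_i$ are independent and centered. By \eqref{eq:lln} their total variance tends to $\E[\sigma^2_{D_1}(U_1)(q_1^{-2}+\nu(q_1))]$. By \eqref{eq:tail},
\[
\max_i\E\big[W_i^2\varepsilon_i^2\ind\{W_i|\varepsilon_i|>t\sqrt n\}\big]\to0\quad\text{for each }t>0,
\]
which is Lindeberg's condition. So the conditional characteristic function converges in probability to a Gaussian one. The first average on the right of \eqref{eq:dec} is $\mathcal G$-measurable and obeys the ordinary central limit theorem. This proves (i).

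For (iv), first put $\mu_\omega(U_i)$ and $\tau$ in place of their estimates. Expanding the square and applying \eqref{eq:lln} gives the limit $\sigma^2$. Restoring the estimates changes the square root by at most $o_\P(1)\{n^{-1}\sum_i(3+W_i)^2\}^{1/2}=o_\P(1)$.

\step{Step 4: part (ii).} Put $J:=W(q)-1$, and let $K$ count the controls whose nearest treated point is the origin. Given the Voronoi cell of the origin, $K$ is Poisson. Hence $\E K=(1-q)/q=\E J$ and $\Var K=\nu_{\rm NN}(q)$. By Step 1, either $J\le1$ or $J\le K$. As $K$ is an integer,
\[
J(J-1)\le K(K-1),
\]
with strict inequality when $J=1/2$. Both claims follow if $J=1$ and $J=1/2$ have positive probability.

Require that, apart from the origin, $B(0,10)$ contain only one control, or only one control and one treated point, all in $B(0,1)$. Require also that the sphere of radius $11$ be $1$-covered. Each version has positive probability. The inner points have radii at most $2$, and any other point $w$ has radius at most $|w|-8$. No tight edge joins an inner point to an outer one, so $J=1$ or $J=1/2$, respectively.

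\step{Step 5: part (iii).} Theorem \ref{thm:bal}(i) gives the first claim, with $b_n=b_{1,n}(\mu_1)-b_{0,n}(\mu_0)$. Next, $\hat\tau^{\rm bc}-(\hat\tau-B_n)$ is a sum over partners $(i,j)$, with coefficients at most $1/n$ in absolute value, of the terms
\[
[\mu_\omega(U_j)-\mu_\omega(U_i)]-[\hat\mu_\omega(\hat U_j)-\hat\mu_\omega(\hat U_i)].
\]
Uniformly in $(i,j)$, such a term is bounded in absolute value by
\[
O_\P(n^{-\gamma})|\hat U_j-\hat U_i|+C|(\hat U_j-\hat U_i)-(U_j-U_i)|+C|U_j-U_i|\max_k|\hat U_k-U_k| .
\]
The maximum is $O_\P(n^{-1/2})$. By \eqref{eq:osc} and Theorem \ref{thm:bal}(iii), the whole sum is $\tO_\P((n^{-\gamma}+\delta_n)h_n)=o_\P(n^{-1/2})$. \qed

\subsection{Proof of Theorem \ref{thm:pair}}

Let $n_1$ be the number of treated units and $j(i)$ the partner of $i$. Then
\[
\hat\tau_{\rm t}=\frac1{n_1}\sum_{D_i=1}(\mu_1-\mu_0)(U_i)+\frac1{n_1}\sum_{D_i=1}(\varepsilon_i-\varepsilon_{j(i)})-\frac n{n_1}\Delta_0(\mu_0).
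\]
Given $\mathcal G$, the differences $\varepsilon_i-\varepsilon_{j(i)}$ are independent and centered, with bounded fourth moments. By Theorem \ref{thm:bal}(iii), their average variance tends to $\E[\sigma_0^2(U)+\sigma_1^2(U)\mid D=1]$. The first two terms therefore have the stated limit, as in Step 3 above. The last is $o_\P(n^{-1/2})$ for $d\le3$ by Theorem \ref{thm:bal}(i). Regression adjustment removes it for every $d$, as in Step 5. \qed

\subsection{Proof of Theorem \ref{thm:rand}}

Multiplied by $\sqrt n$, either statistic is $\sum_sa_s(\bar Y_{s,1}-\bar Y_{s,0})$. The sum runs over matched sets of sizes $n_s\ge2$, with $a_s=n_s/\sqrt n$ (full) or $a_s=\sqrt n/n_1$ (pair). Under permutation the terms are independent and centered. Their total variance is
\[
\hat V:=\sum_sa_s^2\frac{n_s}{n_s-1}S_s^2,
\]
where $S_s^2$ is the sample variance of the outcomes in set $s$.

Let $d_s$ be the diameter of $\{U_i:i\in s\}$. For every $i\in s$, $\E[S_s^2\mid\mathcal G]=\sigma_0^2(U_i)+O(d_s)$, while
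\[
\Var(\bar Y_{s,1}-\bar Y_{s,0}\mid\mathcal G)=\frac{n_s}{n_s-1}\sigma_0^2(U_i)+O(d_s).
\]
We have $\max_sn_s=O_\P(\log n)$ by \eqref{eq:tail}, and $\sum_sd_s=\tO_\P(nh_n)$ by Theorem \ref{thm:bal}(iii). So $\E[\hat V\mid\mathcal G]$ has the same limit as the conditional variance of the statistic. Because $\mu_0=\mu_1$, this limit is $\sigma^2$ or $\sigma_{\rm t}^2$.

By the fourth moment bound, both $\Var(\hat V\mid\mathcal G)$ and the sum of the fourth permutation moments of the terms are $\tO_\P(1/n)$. By Lyapunov's theorem the permutation law converges in probability to $N(0,\sigma^2)$ or $N(0,\sigma^2_{\rm t})$, for every $d$. For $d\le3$ the statistic has the same limit. \qed

\subsection{Proof of Theorem \ref{thm:bal}}

Let $Q:=A\mathcal U/h_n$ and $r_n:=\lceil\log^2n\rceil$. If the sample size is Poisson with mean $n$, the points $Z_i$ form a process $\xi$ satisfying Assumption \ref{asp:poi}, with $a$ independent of $n$. Conditioning on $\#\xi=n$ multiplies probabilities by at most $C\sqrt n$. So an event of probability $O(1/n)$ for $\xi$ has vanishing probability for the actual sample. Regard $g$ as a function on $Q$. Then $g,\lambda_0,\lambda_1$ are $Ch_n$-Lipschitz, and $\nabla g$ is $Ch_n^2$-Lipschitz.

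\step{Step 1: the mean.} Fix a point $x$ of group $1-\omega$. A {\it rule of radius $r$} selects partners for $x$ as a function of $\xi^x\cap B(x,r)$, and commutes with reflection through $x$. Let $G$ and $V$ be the averages of $g(w)-g(x)$ and of $w-x$ over the selected points, or zero if there are none. Suppose that two rules of radius $r\ge1$ disagree with probability $\pi$, and that $B(x,r)\subset Q$. Then
\begin{equation}\label{eq:refl}
|\E[G-G']|\le Ch_n^2\,r^{2+d/2}\,\pi^{1/2}.
\end{equation}
Indeed, Taylor's formula bounds the left side by $Ch_n|\E[V-V']|+Ch_n^2r^2\pi$. Let $P$ be the law of $\xi\cap B(x,r)$ and $\check P$ that of its reflection. Since $V-V'$ is odd under reflection, the Cauchy--Schwarz inequality gives
\[
|\E[V-V']|=\frac12\Big|\int(V-V')\,{\rm d}(P-\check P)\Big|\le2r\pi^{1/2}\Big\{\int\big(\sqrt{{\rm d}P}-\sqrt{{\rm d}\check P}\big)^2\Big\}^{1/2}.
\]
For Poisson laws the last integral is at most
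\[
\sum_{k=0,1}\int_{B(0,r)}\big(\sqrt{\lambda_k(x+w)}-\sqrt{\lambda_k(x-w)}\big)^2{\rm d}w\le Ch_n^2r^{d+2},
\]
which proves \eqref{eq:refl}. If $B(x,r)\not\subset Q$, we still have $|\E[G-G']|\le Ch_nr\pi$. By convexity, such $x$ occupy volume at most $Cnh_nr$.

Let $G_r(x)$ correspond to the optimal matching of $\xi^x\cap B(x,r)$, with $G_0=0$. The rules at radii $r-1$ and $r$ disagree with probability at most $Ce^{-cr}$, by Theorem \ref{thm:local}(i). Telescoping gives
\[
b_{\omega,n}(g):=\frac1n\int_Q\E G_{r_n}(x)\,\lambda_{1-\omega}(x)\,{\rm d}x=O(h_n^2).
\]

\step{Step 2: fluctuations.} By Theorem \ref{thm:local}(i) and the Mecke formula, the oracle imbalance equals $n^{-1}\sum_xG_{r_n}(x)$ except with probability $O(1/n)$. The sum is over the points of group $1-\omega$, and this expression has mean $b_{\omega,n}(g)$.

Partition space into cubes of side $3r_n$. They fall into $2^d$ families, within each of which the sums over cubes are independent. The sum over one cube is at most $Ch_nr_n$ times a Poisson count. By the Marcinkiewicz--Zygmund inequality, the centered average has $L^k$ norm $\tO(n^{-1/2}h_n)$ for every $k$. It is therefore at most $n^{-1/2}h_n^{1/2}$ in absolute value, except with probability $O(1/n)$. This proves (i) for the oracle matching.

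\step{Step 3: estimated distances.} Return to the points $Z_1,\dots,Z_n$. Let $\Omega_n$ be the event that all of $Q$ is $r_n$-covered, that every chain stays within $r_n$ of its start, and that no unit ball holds more than $r_n$ points. By Lemmas \ref{lem:cov} and \ref{lem:chain}, $\P(\Omega_n)\to1$. On $\Omega_n$ all radii are at most $r_n$. By Lemma \ref{lem:str}(i), each cluster then has diameter $O(r_n)$ and contains $\tO(1)$ points.

For $t\le1$ and the vector $y^*$, call an edge {\it critical} if $0<\sk(u,v)\le t$, and a point {\it critical} if $0<|y_w^*|\le t$. Let $N_t$ be the number of critical edges and points.

\begin{lemma}\label{lem:tie}
$\E[N_t\ind_{\Omega_n}]=\tO(nt^\vartheta)$, where $\vartheta=1$ if $d\ge3$ and $\vartheta=1/2$ if $d=2$.
\end{lemma}

Let $\cM$ be the oracle matching and $\hat\cM$ the actual one, whose rescaled costs we denote by $\hat\cc$. Let $N$ be the number of clusters that meet $\cM\triangle\hat\cM$. Both matchings are forests, so $\#(\cM\triangle\hat\cM)=\tO(N)$. Let $\Xi$ be the excess $\cc$-cost of $\hat\cM$ over $\cM$. It equals the right side of \eqref{eq:gap} for $(\hat\cM,y^*)$.

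On $\Omega_n$, \eqref{eq:pert} gives $|\hat\cc-\cc|\le C\delta_n(1+\cc)\le C\delta_n(r_n^p+\sk)$ on every edge. Since $\hat\cM$ minimizes the $\hat\cc$-cost,
\[
\Xi\le\sum_{\cM\triangle\hat\cM}|\hat\cc-\cc|\le\tO(\delta_nN)+C\delta_n\Xi .
\]
Thus $\Xi\le tN/4$ for a deterministic $t=\tO(\delta_n)$.

Conversely, each of the $N$ clusters is incident to a nonzero term on the right of \eqref{eq:gap}. Otherwise $\hat\cM$ would restrict to an optimal matching of that cluster, and would equal $\cM$ there by genericity. A term is incident to at most two clusters. A nonzero term exceeds $t$ unless its edge or point is critical. Hence $\Xi\ge t(N/2-N_t)$, and so
\[
N\le4N_t=\tO_\P(n\delta_n^\vartheta).
\]
This proves (ii). An edge has length at most $1+2r_n^p+\sk$. So the edges of $\cM$ and $\hat\cM$ at the $N$ clusters have total length $\tO(N)$, and all other matched edges have length at most $2r_n$. This proves (iii). It also shows that the two imbalances differ by $\tO_\P(h_n\delta_n^\vartheta)=o_\P(n^{-1/2})$, which completes (i). \qed

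\subsection{Proof of Theorem \ref{thm:sharp}}

Take a nonzero smooth $\psi_0$ with compact support in $(0,1)$, $\int\psi_0=0$, and $|\psi_0|\le1/2$. Put $\psi(x):=\prod_k\psi_0(x_k)$. On $[0,1]^d$ let
\[
ef=\frac{1+\psi}{1+\Lambda},\qquad(1-e)f=\frac\Lambda{1+\Lambda},\qquad Y(0)=Y(1)=\psi(X)+\varepsilon,
\]
with $\varepsilon$ an independent standard normal variable. The coordinates of $X$ are uniform and pairwise independent. So $U=X$, and we may take $A=I$. Rescale by $h:=(n/(1+\Lambda))^{-1/d}$ in place of $h_n$, so that $\lambda_1(x)=1+\psi(hx)$ and $\lambda_0=\Lambda$. The constants below do not depend on the large number $\Lambda$.

Since $\lambda_0$ is constant, \eqref{eq:refl} remains valid. Only points $x$ far from the boundary contribute to $b_n$. By the last claim of Lemma \ref{lem:chain}, the proof of Theorem \ref{thm:local} gives the failure probability $C\Lambda^2e^{-cr}$; the factor $\Lambda^2$ comes from the union bound \eqref{eq:union}. With $r_0:=\lceil\log^2\Lambda\rceil$, telescoping yields
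\[
|\E[G_{r_n}-G_{r_0}]|\le o_\Lambda(1)h^2,
\]
where $o_\Lambda(1)\to0$ as $\Lambda\to\infty$. Also $|\E G_{r_0}|\le Ch^2r_0^{2+d/2}$. The treated form a fraction $1/(1+\Lambda)$ of the population, so $|b_{0,n}(\psi)|\le o_\Lambda(1)h^2$.

Now let $x$ be a control, and match within $B(x,r_0)$. Except with probability $Cr_0^de^{-c\sqrt\Lambda}$, each treated point has a control within $\Lambda^{-1/(2d)}$. Any partner $u'$ of $x$ then satisfies
\[
\cc(u',x)=y_{u'}+y_x\le\Lambda^{-1/(2d)}+\min_u\cc(u,x).
\]
So the optimal rule disagrees with the NN rule with probability at most $Cr_0^{2d}\Lambda^{-1/(2d)}$. Apply \eqref{eq:refl} to these two rules, and telescope the NN rule from radius $r_0$ to $r_n$. This gives $|\E[G_{r_n}-G^{\rm NN}_{r_n}]|\le o_\Lambda(1)h^2$.

The displacement $w$ from $x$ to the nearest treated point has density $\lambda_1(x+w)\exp(-\int_{B(x,|w|)}\lambda_1)$. The exponential factor is radial. Taylor expansion therefore gives, uniformly in $x$ and for some $c_d>0$,
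\[
\E G^{\rm NN}_{r_n}(x)=c_dh^2\Big[(1+\psi)^{-2/d}\Big(\frac{|\nabla\psi|^2}{1+\psi}+\frac12\operatorname{tr}\nabla^2\psi\Big)\Big](hx)+o(h^2).
\]
By integration by parts, the bracket has integral $(1+1/d)\int(1+\psi)^{-1-2/d}|\nabla\psi|^2>0$. Fixing $\Lambda$ large gives $\liminf b_n/h^2>0$. The claims about the test follow from Theorem \ref{thm:main}(i) and the convergence of the permutation law, which was proved for every $d$. \qed

\subsection{Proof of Theorem \ref{thm:local}}

We may assume that $r$ is large and at most $\diam Q$.

\step{Part I: full matching.} Put $s:=r/100$. Let $\Omega$ be the event that every location in $Q\cap B(x,50s)$ has points of both groups at distance less than $s/10$. It fails with probability at most $Ce^{-cr}$. Let $\xi_0$ consist of the treated points of $\xi^x$ in $B(x,30s)$ and its controls in $B(x,30.5s)$. Let $\partial$ be the set of controls of $\xi_0$ outside $B(x,29s)$.

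Consider any configuration obtained by adding to $\xi^x\cap B(x,r)$ points outside $B(x,r/2)$. These points lie in $Q$, or anywhere if $B(x,r)\subset Q$. On $\Omega$, \eqref{eq:rad} holds with $z=x$, $L=10s$, and $\ell=s/10$. So optimal edges that meet $B(x,40s)$ have length at most $s/5$. The optimal edges at the treated points of $\xi_0$ must then be optimal for $\xi_0$ with some exempt set $S\subset\partial$, namely the controls that have a partner outside $\xi_0$. It suffices to show that the matched set of $x$ in $\xi_0$ is the same for all $S\subset\partial$.

In $\xi_0$, treated points have radii at most $0.1s$, and controls at most $0.7s$ by convexity. So tight edges are shorter than $s$, for every $S$. Form $\emptyset=S_0\subset\dots\subset S_m=\partial$ by adding controls one at a time, in order of distance from $x$. Let $\Omega'$ be the event that, for every $S_j$, the chain of each control $v\in B(x,25s)$ stays in $B(v,s)$. By the Mecke formula and the conditional form of Lemma \ref{lem:chain},
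\begin{equation}\label{eq:union}
1-\P(\Omega')\le\E[1+\#\partial]\Big(1+\int_{Q\cap B(x,25s)}\lambda_0\Big)Ce^{-cs}\le Ce^{-cr}.
\end{equation}

Work on $\Omega\cap\Omega'$. Fix $S_j$ and a control $v\in B(x,15s)$. Matched sets have diameter at most $2s$, so all chains in the cluster of $v$ end in $B(v,3s)$. A chain that starts outside $B(x,25s)$ cannot end there. Its first control in $B(x,25s)$ lies outside $B(x,23s)$, and it then moves by at most $s$. The cluster of $v$ therefore lies in $B(v,5s)$ and misses $\partial$.

By Lemma \ref{lem:str}(iii), $y_v^*$ is the same for $S=\emptyset$ and $S=\partial$. By the monotonicity in that lemma, it is the same for {\it every} $S\subset\partial$. The tight edges at a treated point $u\in B(x,14s)$ lead to the minimizers of $\cc(u,v)-y^*_v$ over $v\in B(u,s)$, so they do not depend on $S$ either. The cluster of $x$, which lies in $B(x,6s)$, is thus independent of $S$. The matching on it is the unique optimal matching of that cluster. This proves (i).

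For (ii), almost surely a small enough displacement preserves $\Omega$, the membership of $\xi_0$ and $\partial$, and the unique optimum for each of the finitely many sets $S$. The reduction to $\xi_0$ did not use genericity, so it applies to the displaced configuration.

\step{Part II: pair matching.} Add the points $w$ of $\xi\setminus B(x,r)$ in increasing order of $t=|w-x|$. The process on $Q\cap B(x,t)$ satisfies Assumption \ref{asp:poi} with $a/2$. If $w$ is treated, the control $v_0$ in Lemma \ref{lem:str}(iv) is no farther from $w$ than the nearest free control. If $w$ is a control, apply that lemma to its deletion.

It follows that adding $w$ changes the partner of $x$ only if, just before or just after the addition, either $w$ is not $t/4$-covered or some chain moves more than $t/2$ from its start. By Lemmas \ref{lem:cov} and \ref{lem:chain} and the Mecke formula, the expected number of such $w$ is at most $C\int_r^\infty t^{2d}e^{-ct}{\rm d}t$. \qed

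\section{Proofs of Auxiliary Results}

\subsection{Proof of Lemma \ref{lem:str}}

(i) By \eqref{eq:gap}, a control that is not a sink of $y^*$ belongs to a two-point matched set. Suppose that no sink can be reached from $v_0$ by a tight path. Lower $y^*$ slightly at all reachable controls, and raise it equally at their partners. The result is feasible and optimal, contradicting the minimality of $y^*$.

For each non-sink $v$, with partner $u$, select the edge $uv^+$ of a tight path from $v$ to a sink with the fewest steps. Following the selected edges always leads to a sink. At a sink, $y^*$ is zero or the cost of a matched edge. So every $y_w^*$ is an integer combination of the costs of matched and selected edges. By genericity, no other edge is tight. After contracting the matched sets, each cluster is thus a tree directed toward one set, whose controls are the sinks of the cluster. Both claims follow.

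(ii) We have $y^*\le y$ at controls, with equality at the sink. Identity \eqref{eq:path} gives $y^*\ge y$ at each control of the path. Equality follows, and the path is $y^*$-tight.

(iii) Along the chain $v_0,u_0,\dots,v_m$, replace each edge $u_jv_j$ by $u_jv_{j+1}$. If $y^*_{v_m}>0$, also remove the old edge at $v_m$, whose other end had degree at least two. The new edge set is admissible when $v_0$ is exempt, and every term of \eqref{eq:gap} vanishes for the old $y^*$. That vector thus remains optimal, so the new $y^*$ is no larger at controls. Chains and sinks in other clusters are intact, and (ii) gives equality there.

(iv) Shift the edges along the chain in the same way. When $w$ is added, match it to $v_0$ and put $y_w=\cc(w,v_0)-y^*_{v_0}$. Again every term of \eqref{eq:gap} vanishes. \qed

\subsection{Proof of Lemma \ref{lem:cov}}

By convexity, $Q\cap B(x,t)$ contains a ball of radius $at$ whenever $x\in Q$ and $t\le\diam Q$. Put $\mathcal B(x,R)=\emptyset$ for $R>2\diam Q$. For full matching and smaller $R$, let it be the event that one group has no Poisson point in $B(x,R)$.

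For pair matching, fix small constants $\epsilon\ll\epsilon_0$ and put $M:=5/\epsilon$. Partition $Q\cap B(x,MR)$ into the Voronoi cells of a maximal $\epsilon^2R/2$-separated subset. The cells have diameter at most $\epsilon^2R$ and volume at least $cR^d$. Let $\mathcal B(x,R)$ be the event that, for some cell and group, the Poisson count differs from its mean $m$ by more than $\epsilon m-2$. It has probability at most $Ce^{-cR^d}$.

Write $\#_1$ and $\#_0$ for treated and control counts. Outside $\mathcal B(x,R)$, two facts hold within $B(x,MR)$:
\begin{enumerate}[label=(\alph*)]
\item The $\epsilon^2R$-neighborhood of any set $\mathcal L$ contains at least $(1+a/2)\#_1\mathcal L$ controls.
\item A ball of radius $t\ge2\epsilon^2R$ centered in $Q$ contains at most $Ct^d$ treated points, and at least $ct^d$ if $t\le\diam Q$. Here $C,c$ depend only on $(a,d)$.
\end{enumerate}
Suppose that no $\mathcal B(x,2^j\ell)$ occurs. The largest scale shows that the configuration is solvable. Assume, for a contradiction, that $B(x,\ell)$ contains no free control. The function
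\[
\rho(z):=\min_v\big(\cc(z,v)-y^*_v\big)^{1/p}
\]
is $1$-Lipschitz and vanishes at free controls, so $\rho\le\diam Q$ on $Q$. For a matched edge $uv$ we have $\rho(u)^p\ge|u-v|^p+\rho(v)^p$. Since $p\le2$, this implies
\begin{equation}\label{eq:drop}
\rho(u)^2\ge|u-v|^2+\rho(v)^2 .
\end{equation}

First suppose that $\rho<\epsilon_0\ell$ on $Q\cap B(x,2\ell)$. At a location $z$ on a matched edge, $\rho(z)\ge\rho(u)-|u-z|\ge|z-v|$. So each control in $B(x,\ell)$ is within $\epsilon_0\ell$ of its partner. By (a) with $R=\ell$,
\[
\#_1B(x,t+2\epsilon_0\ell)\ge(1+a/2)\,\#_1B(x,t)\quad\text{for }t\le\ell-2\epsilon_0\ell .
\]
Iterating from $t=\ell/2$ contradicts (b) if $\epsilon_0$ is small.

Hence $\rho\ge\epsilon_0\ell$ somewhere in $Q\cap B(x,2\ell)$. Let $x^*$ maximize $\rho(z)-\epsilon|z-x|/2$ over $Q$, and put $b:=\rho(x^*)$. Then
\[
b\ge\epsilon_0\ell/2,\qquad|x^*-x|\le2b/\epsilon,\qquad\rho(z)\le b+\epsilon|z-x^*|/2 .
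\]
Take the smallest $R=2^j\ell\ge b$, so that $R\le2b/\epsilon_0$. For $t\ge0$ define
\[
\mathcal L_t:=\{z\in Q:\rho(z)-\epsilon|z-x^*|>t\}.
\]
Then $\mathcal L_0\subset B(x^*,2b/\epsilon)$ and $\mathcal L_{b/2}\supset Q\cap B(x^*,b/4)$. So (b) gives $\#_1\mathcal L_0\le C\epsilon^{-d}\#_1\mathcal L_{b/2}$, and the last count is positive.

A control $v\in\mathcal L_t$ is not free. Its partner satisfies $|u-v|\le\rho(u)\le2b+\epsilon|u-v|/2$, whence $\rho(u)\le4b$. By \eqref{eq:drop},
\[
\rho(u)-\rho(v)-\epsilon|u-v|\ge\frac{|u-v|^2}{8b}-\epsilon|u-v|\ge-2\epsilon^2R .
\]
Together with (a), this gives, for $t\ge4\epsilon^2R$,
\[
\#_1\mathcal L_{t-4\epsilon^2R}\ge\#_0\mathcal L_{t-2\epsilon^2R}\ge(1+a/2)\,\#_1\mathcal L_t .
\]
Starting from $t=b/2$ we obtain $(1+a/2)^{\lfloor\epsilon_0/(16\epsilon^2)\rfloor}\le C\epsilon^{-d}$, which is false for small $\epsilon$. \qed

\subsection{Proof of Lemma \ref{lem:chain}}

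Here $\xi$ includes the added points. For full matching, all probabilities are conditional on the configuration outside $B(v_0,r)$.

\step{Step 1: good sites.} Let $\ell$ be a large constant and $L:=1000\ell/a$. We may assume $100L\le r\le\diam Q$. A {\it site} is a point $z\in(\ell/\sqrt d)\mathbb Z^d$ with $B(z,100\ell)\subset Q$. Every location in $Q$ is within $L/4$ of a site. A ball of radius $12L$ contains at most $C_1=C_1(a,d)$ sites.

A site $z$ is {\it usable} if $B(z,6L)$ lies in $B(v_0,r)$ and contains neither $v_0$ nor $x$. It is {\it good} if it is usable and
\begin{enumerate}[label=(G\arabic*)]
\item all of $Q\cap B(z,5L)$ is $\ell$-covered;
\item the points in $B(z,5L)$ are at least $\kappa$ apart, and $|\nabla_v[\cc(u,v)-\cc(u',v)]|\ge\kappa$ for all distinct $u,u',v$ among them.
\end{enumerate}
The gradient vanishes only for collinear triples. So we can choose $\kappa=\kappa(\ell)>0$ such that (G2) fails with probability at most $e^{-\ell^d}$. At a good site, \eqref{eq:rad} holds.

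We claim that, for any $k$ usable sites and with $c$ independent of $\ell$,
\begin{equation}\label{eq:multi}
\P(\text{none of them is good})\le(2e^{-c\ell^d})^k .
\end{equation}
Apply Lemma \ref{lem:cov} at scale $\ell/2$ to an $\ell/2$-net of $Q\cap B(z,5L)$. If $z$ is not good, then for some $R=2^j\ell/2$ an event occurs that has probability at most $Ce^{-cR^d}$ and is determined by $B(z,CR)$. By the Vitali covering lemma, some of these balls $B(z_i,CR_i)$ are disjoint and have triples that cover all $k$ sites. Hence $\sum_iR_i^d\ge ck\ell^d$. Independence and a union bound give the bound $e^{-ck\ell^d}(1+\sum_RCe^{-cR^d})^k$, which implies \eqref{eq:multi} for large $\ell$.

For a usable site $z$, define
\begin{align*}
\mathcal E_z&:=\{z\text{ is good and the chain of $v_0$ has a treated point in }B(z,L)\},\\
\mathcal A_z&:=\{\text{the chain of $v_0$ ends in }B(z,2L)\}.
\end{align*}
Let $\phi\ge0$ be a function of the points outside $B(z,6L)$ and, for pair matching, of which of them are free. Steps 2--4 prove that
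\begin{equation}\label{eq:surgery}
\E[\phi\,\ind_{\mathcal E_z}]\le C_0\,\E[\phi\,\ind_{\mathcal A_z}].
\end{equation}
The constants in those steps may depend on $\ell$ and $\kappa$.

\step{Step 2: the window.} Let $\zeta$ be a generic solvable configuration with exactly one treated point $u$ in $B(z,L)$, and with $|u-z|\ge L-4\ell$. Let $I(\zeta)$ be the set of values $t=y_u$ taken by the optimal vectors $y$ for $\zeta$ such that
\begin{enumerate}[label=(\alph*)]
\item \eqref{eq:rad} holds, and also $t\ge\kappa^p$ in the case of pair matching;
\item some $y$-tight path from $v_0$ to $u$ contains all points of $\zeta\cap B(z,3L)$.
\end{enumerate}
For all other $\zeta$ put $I(\zeta)=\emptyset$. By \eqref{eq:path}, the path in (b) does not depend on $y$. So $I(\zeta)$ is the projection of a polyhedron, hence an interval; write $|I(\zeta)|$ for its length. We show that both sides of \eqref{eq:surgery} can be compared with $\E[\phi(\xi)|I(\xi)|]$.

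\step{Step 3: deletion.} Suppose that $\mathcal E_z\setminus\mathcal A_z$ occurs. Let $u=u_k$ be the first treated point of the chain in $B(z,L)$. Tight edges near $z$ have length at most $2\ell$, so $|u-z|\ge L-4\ell$. The chain continues through points $v=v_{k+1}$, $u'=u_{k+1}$, and $v_{k+2}$.

Delete every matched set that meets $B(z,3L)$, except the pairs $\{v_j,u_j\}$ with $j\le k$. The deleted points are $v$, $u'$, and a further set $\chi$, all in $B(z,4L)$. Call the remaining configuration $\zeta$. Deletion preserves optimality, so $\phi(\zeta)=\phi(\xi)$ and $y_u^*\in I(\zeta)$. Moreover,
\[
y_u^*=\cc(u,v)-\cc(u',v)+y^*_{u'} .
\]
Now delete only the pair $\{v,u'\}$. This does not increase $y^*$ at any control, and by Lemma \ref{lem:str}(ii) it leaves $y^*_{v_{k+2}}$ unchanged. Therefore
\[
y^*_{u'}=\min_{v''\in\zeta\cup\chi}\big[\cc(u',v'')-y^*_{v''}(\zeta\cup\chi)\big]=:\beta(\zeta\cup\chi,u'),
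\]
an expression that {\it does not involve $v$}.

By (G2), $v$ belongs to the set $\Gamma(u,u')$ of locations in $B(z,4L)$ that are at least $\kappa$ from $u$ and $u'$ and at which $\cc(u,\cdot)-\cc(u',\cdot)$ has gradient of norm at least $\kappa$. This set is covered by boundedly many small balls, on each of which one directional derivative exceeds $\kappa/2$. Hence, for every number $\beta$ and interval $I$,
\[
\mathsf{Leb}\{v\in\Gamma(u,u'):\cc(u,v)-\cc(u',v)+\beta\in I\}\le C|I| .
\]
Bound $\phi\,\ind_{\mathcal E_z\setminus\mathcal A_z}$ by the sum, over all choices of $(v,u',\chi)$ in $\xi\cap B(z,4L)$, of
\[
\phi(\zeta)\,\ind\big\{v\in\Gamma(u,u'),\ \cc(u,v)-\cc(u',v)+\beta(\zeta\cup\chi,u')\in I(\zeta)\big\}.
\]
Here $\zeta$ is the rest of $\xi$, and $u$ is determined by $\zeta$. Apply the Mecke formula for each value $j$ of $\#\chi$, and integrate over $v$ first. This gives
\begin{equation}\label{eq:upper}
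\E[\phi\,\ind_{\mathcal E_z\setminus\mathcal A_z}]\le C\sum_{j\ge0}\frac{C^j}{j!}\E[\phi(\xi)|I(\xi)|]\le C\,\E[\phi(\xi)|I(\xi)|].
\end{equation}

\step{Step 4: insertion.} Fix $\zeta$, a value $t\in I(\zeta)$, and a corresponding $y$. By tightness, $y_{u_j}-t$ depends only on $\zeta$ for each treated point $u_j$ on the path. Thus
\[
\min_{u_j\in B(z,3L)}[\cc(u_j,w)-y_{u_j}]=\Psi(w)-t,\qquad w\in B(z,L),
\]
where $\Psi$ depends only on $\zeta$, is $C$-Lipschitz, and satisfies $\Psi\le\cc(u,\cdot)$. By \eqref{eq:rad}, every treated point $u''$ outside $B(z,3L)$ has $\cc(u'',w)-y_{u''}>L^p$. Consequently, a new control $v^*\in B(z,L)$ with
\begin{equation}\label{eq:attach}
y_{v^*}=\Psi(v^*)-t\le L^p
\end{equation}
has nonnegative slack to all old treated points, and is tight with a point of the path. We arrange for such a control to be a sink.

\medskip\noindent{\it Pair matching.} We have $\Psi(u)\le0$, and $\Psi>t$ on $B(z,\ell)$ for every $t\in I(\zeta)$. So on each segment from $u$ to a point of $B(z,\ell)$, the set $\{\Psi\in I(\zeta)\}$ has length at least $c|I(\zeta)|$. It lies in $Q$, and by (a) it is at distance at least $\kappa$ from $u$. In polar coordinates about $u$, these locations therefore have volume at least $c|I(\zeta)|$. For any such location $v^*$, take $t=\Psi(v^*)$ and add $v^*$ as a free control with $y_{v^*}=0$. Then \eqref{eq:attach} holds.

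\medskip\noindent{\it Full matching.} Put $b:=|u-z|$, $x_1:=(2u+z)/3$, and $x_2:=(u+2z)/3$. By convexity, $Q$ contains the balls of radius $30\ell$ about $x_1$ and $x_2$. No treated point is nearer to $z$ than $u$. So for $v^*\in B(x_1,\ell)$,
\[
R:=(\Psi(v^*)-t)^{1/p}\in[b/3-2\ell,\ b/3+\ell].
\]
Choose a unit vector $\mathbf e$ within $\ell/L$ of $(z-u)/b$. Add the control $v^*$, the treated point $u^*:=v^*+R\mathbf e\in B(x_2,4\ell)$, and a second control $v^{**}\in B(u^*,\ell)$. Make these three points a matched set, with
\[
y_{u^*}=0,\qquad y_{v^*}=R^p,\qquad y_{v^{**}}=\cc(u^*,v^{**}).
\]
Then \eqref{eq:attach} holds. By (a) and (b), every old point $w$ has $|w-z|\ge L-6\ell$ and $|w-z|-\rho_w\ge L-7\ell$. Since $u^*,v^{**}\in B(z,L/3+5\ell)$, their slacks to old points are positive. Now let $t$ range over $I(\zeta)$, and note that $|\partial R/\partial t|\ge c$. In polar coordinates about $v^*$, the triples $(v^*,u^*,v^{**})$ so obtained have measure at least $c|I(\zeta)|$.

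\medskip
In both designs, \eqref{eq:gap} shows that the extended matching and the extended $y$ are optimal. In particular $\phi$ is unchanged. An initial part of the old path, followed by $v^*$, is a tight path from $v_0$ to a sink. The new configuration is generic outside a null set, so this path is the chain of $v_0$ by Lemma \ref{lem:str}(ii). Thus $\mathcal A_z$ occurs. The inserted points can be recovered from the new configuration: $v^*$ is the end of the chain, and the others complete its matched set. Each configuration therefore arises from at most one insertion, and the Mecke formula gives
\[
c\,\E[\phi(\xi)|I(\xi)|]\le\E[\phi\,\ind_{\mathcal A_z}].
\]
With \eqref{eq:upper}, this proves \eqref{eq:surgery}.

\step{Step 5: exponential decay.} Call two sites adjacent if they are within distance $L$, and fix a site $z_0$ within $L/4$ of $v_0$. Let $T(z)$ be the least number of good sites on a walk through adjacent sites from $z_0$ to $z$. Let $\mathcal V$ be the set of sites within $L/4$ of the polygonal line traced by the chain. It is connected and contains $z_0$. Put $N:=\max_{\mathcal V}T$, with $N=0$ if the configuration is unsolvable. The variable $N$ is bounded.

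For each $m=1,\dots,N$, some good site in $\mathcal V$ has $T=m$. At a good site $z\in\mathcal V$ the event $\mathcal E_z$ occurs, because nearby tight edges have length at most $2\ell$. Hence, for $\theta>0$,
\[
\frac{e^{\theta N}-1}\theta\le\sum_{m=1}^Ne^{\theta m}\le\sum_{z\text{ usable}}e^{\theta T(z)}\ind_{\mathcal E_z}.
\]
Let $T_z$ be the value of $T(z)$ when all sites within $12L$ of $z$ are declared not good. Then $T_z\le T(z)\le T_z+C_1$, and $\phi=e^{\theta T_z}$ is allowed in \eqref{eq:surgery}. The event $\mathcal A_z$ occurs for at most $C_1$ sites. It implies $T(z)\le N+C_1$, as one sees by following the segment from the end of the chain to $z$. Therefore
\[
\E e^{\theta N}-1\le\theta\,C_0C_1e^{2\theta C_1}\,\E e^{\theta N},
\]
and $\E e^{\theta N}\le2$ for a small constant $\theta$.

Put $k:=\lfloor r/(2L)\rfloor$. If the chain leaves $B(v_0,r)$ and $N<k/2$, then some self-avoiding walk of $k$ sites from $z_0$ has fewer than $k/2$ good sites. All but $2C_1$ of its sites are usable. By \eqref{eq:multi}, this has probability at most
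\[
(2C_1)^k(2e^{-c\ell^d})^{k/2-2C_1}\le Ce^{-k},
\]
once $\ell$ is fixed large enough. Since $\P(N\ge k/2)\le2e^{-\theta k/2}$, the bound follows.

\step{Step 6: large control intensity.} For the last claim, replace (G2) by the condition that the treated points in $B(z,5L)$ are more than $3\kappa$ apart and that each has two controls within $\kappa$. Choose $\kappa$ small and then $\Lambda$ large. Then \eqref{eq:multi} holds uniformly in $\Lambda$.

Let $z$ be good, and let a control lie within $\kappa$ of a treated point $u\in B(z,L)$. Any tight edge at this control joins two points of radius at most $\kappa$, so its other end is $u$. Thus $u$ has degree at least two and lies on no chain. Hence $\mathcal E_z$ is empty and $N=0$, and the last paragraph of Step 5 completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:tie}}

Write $y=y^*$, and let $\xi$ denote the sample configuration. We first show that every critical slack or dual value has the form
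\begin{equation}\label{eq:form}
\pm[\cc(u,v_1)-\iota\,\cc(u,v_2)]+\beta,\qquad\iota\in\{0,1\},\quad v_1\ne v_2 .
\end{equation}
Here $\beta$ is given by one of boundedly many formulas, in terms of $\xi\setminus\{u\}$ and a bounded number of its points, which we call named.

Suppose first that $u$ is the partner of a non-sink $v$, and let $v^+$ be the next control on the chain. By Lemma \ref{lem:str}(ii), $y_{v'}$ can be computed in $\xi\setminus\{u,v\}$ whenever the chain of $v'$ avoids $v$. This applies to $v^+$. So
\[
y_u=\cc(u,v^+)-y_{v^+},\qquad y_v=\cc(u,v)-\cc(u,v^+)+y_{v^+}
\]
have the required form. Now let $v'\notin\{v,v^+\}$. If its chain avoids $v$, use
\[
\sk(u,v')=\cc(u,v')-\cc(u,v^+)+y_{v^+}-y_{v'}.
\]
Otherwise use $\sk(u,v')=\cc(u,v')-\cc(u,v)-(y_{v'}-y_v)$. By \eqref{eq:path}, the last difference is a maximum over paths from $v'$ to $v$, and so involves only $v$ and the optimal matching of $\xi\setminus\{u,v\}$.

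At a sink, or a partner of a sink, $y$ is zero or the cost of an incident matched edge. This gives \eqref{eq:form} for these dual values, and for the slack of an unmatched edge between two such points. The remaining edges join a partner of a sink to a non-sink $v'$. For them, let the partner of $v'$ play the role of $u$, and use the formula above for the dual value of a non-sink.

On $\Omega_n$, the point $u$ and all named points are within $R:=Cr_n$ of one another. With $b:=|v_1-v_2|$, we claim that, uniformly in $\beta$,
\begin{equation}\label{eq:vol}
\mathsf{Leb}\{u\in B(v_1,R):|\cc(u,v_1)-\iota\,\cc(u,v_2)-\beta|\le t\}=\tO\big(t^\vartheta(1+\iota/b)\big).
\end{equation}
For $\iota=0$, use polar coordinates. For $\iota=1$, let $s_k:=|u-v_k|$, and let $s_0$ be the distance from $u$ to the line through $v_1$ and $v_2$. The volume element is $Cb^{-1}s_0^{d-3}s_1s_2\,{\rm d}s_1{\rm d}s_2$. For fixed $s_2$, the integral of $s_1\,{\rm d}s_1$ over the set in question is at most $2R^{2-p}t$. This proves \eqref{eq:vol} for $d\ge3$. For $d=2$, first discard the strip $s_0\le\sqrt t$, which has area $O(R\sqrt t)$.

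Fix the index of $u$ and condition on all other points. The position of $u$ has density at most $C/n$. We may assume that no unit ball holds more than $r_n$ of the other points. Given $v_1$, and $v_2$ if $\iota=1$, there are then $\tO(1)$ choices for the remaining named points. Since $d\ge2$,
\[
\E\sum_{0<|v_1-v_2|\le R}\big(1+|v_1-v_2|^{-1}\big)=\tO(n).
\]
Summing \eqref{eq:vol} over these choices and over the $n$ indices of $u$ proves the lemma. \qed

\end{document}
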